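\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\cir}{circ}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\eps}{\epsilon}

\title{The Longest Cycle of Sparse Random Graphs\\ with Independent Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotic length of the longest cycle in a supercritical random graph with independent edges, bounded expected degrees and weak expansion. It equals the largest number of vertices that can be covered by disjoint cycles. If all expected degrees tend to $c>1$, it is $(f(c)+o(1))n$ for a continuous function $f$ that does not depend on the model. In particular, the longest cycle of $\mathcal G(n,c/n)$ has a scaling limit for every $c>1$. The percolated hypercube has the same limit, and so contains a cycle of linear length throughout its supercritical phase. For stochastic Kronecker graphs with a positive generating matrix we locate the threshold for linear cycles, which in general lies strictly above the threshold for the giant component.
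\end{abstract}

\section{Introduction}

The phase transition of Erd\H{o}s and R\'enyi \cite{ER} creates more than a giant component. Ajtai, Koml\'os and Szemer\'edi \cite{AKS81} proved that for every $c>1$ the graph $\mathcal G(n,c/n)$ has a path through a positive fraction of its vertices, and that this fraction tends to $1$ as $c\to\infty$; see also \cite{FdlV,Frieze}. The giant component has since been located in many other models, because its size can be read from a branching process. The longest cycle is the solution of a global optimization problem, and much less is known about it. We show that it too is determined, to first order, by the local structure of the graph.

Let $V$ be a set of $n$ vertices and let $\cP=(p_{xy})$ be a symmetric matrix of probabilities with zero diagonal. In the random graph $G(\cP)$, each edge $xy$ is present independently with probability $p_{xy}$. Write $w(X,Y)=\sum_{x\in X,\,y\in Y}p_{xy}$. Examples include $\mathcal G(n,p)$ and bond percolation on any host graph. Another is the stochastic Kronecker graph \cite{Leskovec}, in which $V=[k]^t$ and the edge probabilities are the entries of $P^{\otimes t}$ for a fixed symmetric $k\times k$ matrix $P$. Loops are ignored throughout. We write $\cir(G)$ for the length of the longest cycle of $G$, and $\nu(G)$ for the largest number of vertices covered by vertex-disjoint cycles.

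Two questions have guided work on $\cir(G)$ at constant average degree. The first is whether $\cir(\mathcal G(n,c/n))/n$ converges. Anastos and Frieze \cite{AF} proved that it does for sufficiently large $c$, and Anastos \cite{Anastos} extended this to $c\ge20$. The second is whether linear cycles appear together with the giant component when the host graph has poor expansion. The standard test case is the hypercube $Q^d$, where the giant component appears at $p=1/d$ \cite{AKS82}. Erde, Kang and Krivelevich \cite{EKK} asked whether there is a cycle of length $\Omega(2^d)$ at $p=c/d$ for every $c>1$. A cycle of length $\Omega(2^d/(d\log d))$ was found in \cite{DEKK}, and Anastos, Diskin, Erde, Kang, Krivelevich and Lichev \cite{ADEKKL} obtained a nearly spanning cycle for large $c$. To our knowledge neither question has been settled for all $c>1$. For other recent work on percolation in general finite graphs, see \cite{CMW,DKKM}.

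Call a sequence of matrices $\cP$ \emph{admissible} if there are constants $1<c_-\le c_+$ and integers $D=D(n)\to\infty$ with the following properties.
\begin{itemize}
\item[(A1)] Every expected degree $w(x,V)$ lies in $[c_-,c_+]$, and $\max p_{xy}=o(1/\ln^2D)$.
\item[(A2)] $w(S,S)=o(|S|)$, uniformly over sets $S$ with $|S|\le D^{12}$.
\item[(A3)] For each fixed $\delta>0$ and all large $n$, we have $w(S,V\setminus S)\ge n/D$ whenever $\delta n\le|S|\le(1-\delta)n$.
\end{itemize}
Thus balanced cuts may be sparse, provided that small sets expand up to a corresponding size. No symmetry is assumed, and $D$ may grow arbitrarily slowly. Our main result is the following.

\begin{theorem}\label{T:main}
There is a continuous nondecreasing function $f\colon(1,\infty)\to(0,1]$ such that the following statements hold asymptotically almost surely.
\begin{enumerate}
\item\label{M:nu} If $\cP$ is admissible and $G=G(\cP)$, then $\cir(G)=\nu(G)-o(n)$.
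\item\label{M:f} If moreover all expected degrees are $c+o(1)$, then $\cir(G)=(f(c)+o(1))n$.
\item\label{M:er} For every $c>1$, $\cir(\mathcal G(n,c/n))=(f(c)+o(1))n$.
\item\label{M:cube} For every $c>1$, bond percolation on $Q^d$ with $p=c/d$ has a longest cycle of length $(f(c)+o(1))2^d$.
\item\label{M:exp} For every $c>1$ and $\zeta>0$, bond percolation with $p=c/d$ on any $d$-regular graph with $d\to\infty$ and second largest eigenvalue at most $(1-\zeta)d$ has a longest cycle of length $(f(c)+o(1))n$.
\end{enumerate}
\end{theorem}

Items (\ref{M:er}) and (\ref{M:cube}) answer the two questions above. The quantity $\nu(G)$ in item (\ref{M:nu}) is computable in polynomial time: add a loop of weight zero at each vertex, give the edges weight one, and find a $2$-factor of maximum weight. Passing from one cycle to a union of cycles is also a step in the non-rigorous cavity calculation of Marinari and Semerjian \cite{MS}.

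For stochastic Kronecker graphs, Radcliffe and Young \cite{RY} showed that the giant component is governed by the product of the column sums $c_1,\dots,c_k$ of $P$, with threshold $\prod_ic_i=1$. Long cycles are governed by a different parameter. If $P$ has positive entries, Sinkhorn's theorem \cite{Sinkhorn} gives a unique positive diagonal matrix $R=\mathrm{diag}(r_1,\dots,r_k)$ for which $RPR$ is doubly stochastic. Put
\[ \kappa(P)=(r_1r_2\cdots r_k)^{-2/k}. \]

\begin{theorem}\label{T:kron}
Let $k\ge2$, let $P\in[0,1]^{k\times k}$ be symmetric, and let $n=k^t$. The following statements hold asymptotically almost surely.
\begin{enumerate}
\item\label{K:sub} If $P$ is positive and $\kappa(P)<1$, then $\cir(G(P^{\otimes t}))\le n^{1-\zeta}$ for some constant $\zeta>0$.
\item\label{K:sup} If $P$ is positive and $\kappa(P)>1$, then $\cir(G(P^{\otimes t}))=(1-o(1))n$.
\item\label{K:crit} If all column sums of $P$ equal $1$ and the graph of its nonzero entries is connected and non-bipartite, then $\cir(G(cP^{\otimes t}))=(f(c)+o(1))n$ for every $c>1$.
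\end{enumerate}
\end{theorem}

We will see that $\kappa(P)^k\le\prod_ic_i$, with equality only when the column sums agree. Hence there is in general a phase with a giant component but no linear cycle. For $P=\left[\begin{smallmatrix}\alpha&\beta\\\beta&\gamma\end{smallmatrix}\right]$ one finds $\kappa(P)=\beta+\sqrt{\alpha\gamma}$, whereas the giant component appears at $(\alpha+\beta)(\beta+\gamma)=1$.

To prove Theorem \ref{T:main} we relax the problem, allowing a union of paths and cycles but charging a penalty $\ell$ for each end of a path. For fixed $\ell$ the optimum is a local quantity. We first show that it converges uniformly as $\ell\to\infty$, and this lets us set aside a few edges for sprinkling at negligible cost. We then use a small part of an optimal solution as a network through which the remaining paths are joined, until their average length is polynomial in $D$. Finally we join these long paths into one cycle through a sparse connected core.

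\section{Definitions and Tools}

We abbreviate ``asymptotically almost surely'' to a.a.s., and an a.a.s.\ statement containing $o(\cdot)$ means convergence in probability. The ball of radius $r$ about $x$, viewed as a rooted induced subgraph, is $B(x,r)$. Note that (A2) forces $D^{12}<n$ for large $n$.

\subsection{Penalized $2$-matchings}

A \emph{$2$-matching} of a graph $H$ is a set $F$ of edges in which every vertex has degree at most two. A vertex is \emph{covered} if its $F$-degree is positive, and is an \emph{end} if its $F$-degree is one. For a positive integer $\ell$, let
\[ \Phi_\ell(F)=|F|-\ell\cdot\#\{\text{ends of }F\},\qquad \nu_\ell(H)=\max_F\Phi_\ell(F). \]
A maximizer is called \emph{$\ell$-optimal}. For a graph $H$ on $n$ vertices,
\begin{equation}\label{E:sandwich}
\cir(H)\le\nu(H)\le\nu_{\ell+1}(H)\le\nu_\ell(H)\le n.
\end{equation}
Adding an edge to $H$ raises $\nu_\ell(H)$ by at least $0$ and at most $2\ell+1$. Every path in $H$ has at most $\nu_\ell(H)+2\ell$ edges.

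\subsection{Branching processes and concentration}

Let $\cT_x$ be the branching process with types in $V$ that starts from one individual of type $x$, and in which an individual of type $y$ has independent Poisson$(p_{yz})$ numbers of children of each type $z$. Assume (A1). For fixed $r$, the balls of radius $r$ about two distinct vertices of $G(\cP)$ can be coupled with the first $r$ generations of two independent such processes, with error probability $O(\max p_{xy})$; compare \cite{BJR}. By Chebyshev's inequality, for every bounded function $g$ of a rooted graph, a.a.s.
\begin{equation}\label{E:local}
\frac1n\sum_xg(B(x,r))=\frac1n\sum_x\e\,g(\text{first $r$ generations of }\cT_x)+o(1).
\end{equation}
In particular, only $o(n)$ of these balls contain a cycle. Chebyshev's inequality also gives, a.a.s.,
\begin{equation}\label{E:deg}
\sum_x\deg(x)^2\le4c_+^2n.
\end{equation}

Say that an edge $uv$ is \emph{$h$-deep at $u$} if some path of length $h$ begins with $u,v$. A path is \emph{$h$-bare} if no edge outside it is $h$-deep at one of its interior vertices. A vertex $u$ is \emph{$r$-slow} if some vertex lies at distance $r$ from $u$ but $|B(u,r)|<r^2$.

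\begin{lemma}\label{L:bp}
Assume \textup{(A1)}. There are constants $C$ and $\mu<1$, and a sequence $\xi_r\to0$, depending only on $c_\pm$, such that for fixed $b,h,r$, a.a.s.
\begin{enumerate}
\item at most $C\mu^bn$ vertices are the start of an $h$-bare path of length $b$;
\item at most $\xi_rn$ vertices are $r$-slow.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{E:local} it is enough to consider the root of $\cT_x$. Let $\rho(x)$ be the survival probability of $\cT_x$. Comparison with the Poisson$(c_-)$ branching process gives $\rho\ge\rho_0$ for a constant $\rho_0>0$. Put $y=\cP\rho$, so that $\rho=1-e^{-y}$ and $y\ge\rho_0$. Then $ye^{-y}\le\mu\rho$, where $\mu=\rho_0/(e^{\rho_0}-1)<1$. No side branch at an interior vertex of a bare path survives forever. The expected number of bare paths of length $b$ from the root $x_0=x$ is therefore at most
\[ \sum_{x_1,\dots,x_b}\ \prod_{i=1}^bp_{x_{i-1}x_i}\prod_{i=1}^{b-1}e^{-y(x_i)}\cdot\frac{\rho(x_b)}{\rho_0}\le\frac{c_+\mu^{b-1}}{\rho_0}, \]
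as one sees by summing over $x_b,x_{b-1},\dots,x_1$ in turn.

For the second part, a generation of size $j$ is followed by one whose size is Poisson with mean in $[c_-j,c_+j]$. Fix $J$. A generation of size at most $J$ is the last one with probability at least $e^{-c_+J}$. So the probability that the first $\lfloor r/2\rfloor$ generations all have size in $[1,J]$ tends to $0$ as $r\to\infty$. Once a generation exceeds $J$, Chernoff's bound shows that every later generation is at least $(1+c_-)/2$ times the preceding one, except with a probability that tends to $0$ as $J\to\infty$. If this growth starts by generation $r/2$ and $r$ is large, generation $r$ has size more than $r^2$.
\end{proof}

We use the following inequalities; see \cite{JLR}. If $X$ is a sum of independent variables with values in $[0,b]$, then $\p(X\le\e X/2)\le e^{-\e X/(8b)}$. For a sum of independent indicators, $\p(X\ge j)\le(e\,\e X/j)^j$. Finally, let $I_i$ be the indicator that a set $A_i$ is contained in a random set whose elements are chosen independently, and let $X=\sum_iI_i$. Janson's inequality states that
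\[ \p(X=0)\le\exp\bigl(-(\e X)^2/\bar\Delta\bigr),\qquad\bar\Delta=\sum_{i,j:\,A_i\cap A_j\ne\emptyset}\e I_iI_j, \]
where the sum is over ordered pairs and includes $i=j$.

\section{Key Results}

This section contains the three ingredients described in the introduction. The first says that the penalty can be raised at little cost. Its proof uses exchanges related to the rotations of P\'osa \cite{Posa}, and needs no sprinkling.

\begin{theorem}\label{T:ends}
Assume \textup{(A1)} and let $G=G(\cP)$. There is $\ell_0$, depending only on $c_\pm$, such that for fixed $\ell\ge\ell_0$, a.a.s.\ every $\ell$-optimal $2$-matching of $G$ has at most $\ell^{-4/3}n$ ends. Consequently, for fixed $\ell'\ge\ell\ge\ell_0$, a.a.s.
\[ \nu_{\ell'}(G)\ge\nu_\ell(G)-4\ell^{-1/3}n. \]
\end{theorem}

\begin{proof}
Let $F$ be $\ell$-optimal. Call a path of $G$ \emph{improving} if it joins two ends, contains fewer than $2\ell$ edges of $F$, has no end in its interior, and uses an edge of $F$ at each of its covered interior vertices. The symmetric difference of $F$ with such a path is a $2$-matching with two fewer ends and larger $\Phi_\ell$. So no improving path exists. In particular, each path component of $F$ has at least $2\ell$ edges.

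Let $h=\lfloor\ell/2\rfloor$, and choose $b=O(\ln h)$ with $C\mu^b\le h^{-2}$ in Lemma \ref{L:bp}. The \emph{tail} of an end $x$ is the path of length $h$ in $F$ that starts at $x$. Tails are pairwise disjoint. Call $x$ \emph{good} if $B(x,4h)$ is a tree and no vertex of its tail starts an $h$-bare path of length $b$. A.a.s., for every choice of $F$, at most $n/h^2+o(n)$ ends are not good.

The tail of a good end has at least $\lfloor h/b\rfloor$ interior vertices $u$ at which some edge outside $F$ is $h$-deep. For each such $u$, follow one path of length $h$ that begins with such an edge, stopping if it reaches a covered vertex. Call the result a \emph{branch}, and call that covered vertex, if there is one, its \emph{foot}. Branches from the same end are disjoint and do not return to its tail, since $B(x,4h)$ is a tree. We make three observations.

First, branches from different ends share no uncovered vertex. Otherwise parts of the two tails and the two branches would form an improving path. Hence at most $n/h$ branches have no foot.

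Second, every foot is at $F$-distance more than $2h$ from every end. Let $y$ be the foot of a branch from $x$. If $y$ were that close to $x$, there would be a cycle in $B(x,4h)$. If it were that close to another end $x'$, we could follow the tail of $x$, then the branch, and then $F$ from $y$ to $x'$. This is an improving path, with at most $3h$ edges in $F$.

Third, distinct feet are at $F$-distance more than $h$. A path of length at most $h$ in $F$ between two feet avoids all tails, by the second observation. If the feet come from the same end $x$, this path creates a cycle in $B(x,4h)$. If they come from different ends, it combines with the two branches and parts of the two tails to give an improving path.

No foot lies on a cycle of length at most $2h$, since its end is good. So the $F$-neighborhoods of radius $\lfloor h/2\rfloor$ of the feet are disjoint and have at least $h$ vertices each. The set $Y$ of feet thus has size at most $n/h$. Branches with the same foot arrive by different edges, by the first observation. By \eqref{E:deg} and the Cauchy--Schwarz inequality, the number of branches with a foot is at most $\sum_{y\in Y}\deg(y)\le2c_+n/\sqrt h$. The number of ends is therefore at most
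\[ \frac{2c_+n/\sqrt h+n/h}{\lfloor h/b\rfloor}+\frac n{h^2}+o(n), \]
which is less than $\ell^{-4/3}n$ when $\ell$ is large.

Evaluating $\Phi_{j+1}$ at a $j$-optimal $2$-matching gives $\nu_{j+1}\ge\nu_j-j^{-4/3}n$. Summing over $\ell\le j<\ell'$ proves the last statement.
\end{proof}

For the rest of this section $\cP$ is admissible and $\eps>0$ is a constant with $(1-3\eps)c_->1$. Let $G_0,G_1,G_2,G_3$ be independent, where $G_0$ has the law of $G((1-3\eps)\cP)$ and each of the others has the law of $G(\eps\cP)$. Their union can be coupled inside $G(\cP)$.

The second ingredient turns paths of constant length into paths of average length polynomial in $D$. It maintains an expanding network under deletions by removing the sets that stop expanding, as in expander pruning \cite{SW}.

\begin{theorem}\label{T:lengthen}
For every $\delta\in(0,1/4)$ there are $\ell_1$ and $\tau>0$ such that, for fixed $\ell\ge\ell_1$ and large $n$, the following holds with probability at least $1-\delta$. For every $T\subseteq V$ with $|T|\le\tau n$, the graph $(G_0\cup G_1)-T$ contains a family of at most $2n/D^{12}$ disjoint paths that covers at least $\nu_\ell(G_0)-7\delta n$ vertices.
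\end{theorem}

\begin{proof}
We choose, in this order, a small constant $\eta$, large integers $a$ and $s$, and then $\tau$ and $\ell_1$. Put $N=n/a$.

\emph{Runs and pieces.} An $\ell$-optimal $2$-matching of $G_0$ has at least $\nu_\ell(G_0)\ge0$ edges and at most $n/\ell$ ends. A.a.s.\ only $o(n)$ of its cycles have length at most $\ell$. Deleting one edge from each cycle leaves at most $2n/\ell$ paths, which cover at least $\nu_\ell(G_0)$ vertices. Cut these into paths with exactly $as$ vertices, called \emph{runs}. If $\ell_1\ge2as/\delta$, at most $\delta n$ vertices are left over. Cut each run into $s$ paths with $a$ vertices, called \emph{pieces}. There are at most $N/s$ runs and at most $N$ pieces.

Initially call every piece \emph{active}. While some active piece $I$ has $w(I,U)<\eta a$, where $U$ is the union of the currently active pieces, declare $I$ \emph{passive}. At the end, the union $X$ of the passive pieces satisfies $w(X,X)\le2\eta n$ and spans at least $|X|/2$ edges of $G_0$. A given set of this weight spans $\delta n/2$ edges with probability at most $(2e\eta/\delta)^{\delta n/2}$, which is below $3^{-n}$ for small $\eta$. A union bound shows that a.a.s.\ $|X|\le\delta n$.

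\emph{The network.} Reserve each run independently with probability $\delta$. A.a.s.\ the reserved runs contain at most $2\delta n$ vertices. Let $\cB$ be the set of active pieces in reserved runs. Call an active piece $I$ \emph{rich} if $w(I,\bigcup\cB)\ge\delta\eta a/2$. This weight has mean at least $\delta\eta a$, and is a sum of independent terms of size at most $a^2s\max p_{xy}=o(1)$. So each active piece is rich with probability $1-o(1)$.

Let $\Gamma$ be the multigraph on the active pieces formed by the edges of $G_1$ between distinct pieces. Set
\[ \lambda=\eps\delta\eta a/4,\qquad\Lambda=c_+a,\qquad\Delta=10\Lambda,\qquad K=\lfloor D^{12}/a\rfloor. \]
Expected degrees in $\Gamma$ are at most $\Lambda$. Call a set $\cS\subseteq\cB$ of $j\le K$ rich pieces \emph{poor} if it is connected in $\Gamma$ and sends fewer than $j$ edges to $\cB\setminus\cS$. By (A2), the expected number of these edges is at least $\lambda j$. For large $a$ there are fewer than $j$ of them with probability at most $e^{-\lambda j/8}$, independently of the edges inside $\cS$. By Cayley's formula, the expected number of $j$-vertex subtrees of $\Gamma$ containing a given piece is at most $j^{j-2}\Lambda^{j-1}/(j-1)!\le(e\Lambda)^{j-1}$. A given piece thus lies in a poor set with probability at most
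\[ \sum_{j\ge1}(e\Lambda)^{j-1}e^{-\lambda j/8}\le2e^{-\lambda/8}. \]

Call an active piece \emph{bad} if it is not rich, lies in a poor set, has no neighbor in $\cB$, or has degree more than $\Delta$. A rich piece has no neighbor in $\cB$ with probability at most $e^{-\lambda}$. Also $\e[\deg(I)\mathbf 1_{\deg(I)>\Delta}]\le e^{-\Lambda}$ for large $a$. Since $\lambda$ and $\Delta$ are proportional to $a$, Markov's inequality lets us fix $a$, independently of $s$, so that with probability at least $1-\delta/2$ there are at most $\delta N$ bad pieces and at most $\delta N/(8\Delta)$ edges of $\Gamma$ meet them. The rest of the argument is deterministic.

\emph{Joining paths.} Let $T$ be given. Discard the unreserved runs that meet $T$, which costs at most $as\tau n\le\delta n$ vertices if $\tau$ is small. The other unreserved runs form our initial family of paths.

Each member of $\cB$ will be \emph{live} or \emph{dead}. At the start, the dead ones are those that are bad or meet $T$. Whenever a $\Gamma$-connected set $\cS$ of at most $K$ live members sends fewer than $|\cS|/3$ edges to the other live members, we \emph{prune} it by declaring its members dead. When no more pruning is possible, every set $\cS$ of at most $K$ live members sends at least $|\cS|/3$ edges to the other live members, as one sees by considering its components. Balls of radius $r$ in the live part of $\cB$ then have size at least $\min\{K,e^{r/(4\Delta)}\}$.

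Call a piece of an initial path \emph{usable} if it is active, is not bad, and has no dead neighbor in $\cB$. Such a piece has a live neighbor in $\cB$. We keep the following invariant: every usable piece is a subpath of a current path, and every current path begins and ends with a usable piece. After each round of pruning we restore it by trimming the paths and discarding any path with no usable piece.

Suppose there are $m>N/K$ current paths. Choose one end piece of each, and a live neighbor of that piece. The balls of radius $r=\lfloor4\Delta\ln(N/m)\rfloor+1$ about these $m$ neighbors each have more than $N/m$ members, so two of them meet. Thus the end pieces $I,I'$ of two different paths are joined in $\Gamma$ through at most $2r+1$ live members of $\cB$. Pieces are connected in $G_0$, so we obtain a path in $G_0\cup G_1$ from $I$ to $I'$ whose interior lies in these members. Use it to join the two paths, dropping any unneeded parts of $I$ and $I'$. Declare the members just used dead, which makes $I$ and $I'$ unusable. Then prune, trim and repeat. The process ends with at most $N/K\le2n/D^{12}$ paths.

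\emph{The loss.} The number of members of $\cB$ used in joins is at most
\[ \sum_{m\le N/s}\bigl(8\Delta\ln(N/m)+3\bigr)\le\frac{11\Delta N\ln(e^2s)}s. \]
Let $E$ be the number of edges of $\Gamma$ that meet a member of $\cB$ which was dead at the start or was used in a join. For large $s$ and small $\tau$,
\[ E\le\frac{\delta N}{8\Delta}+\Delta\left(\tau aN+\frac{11\Delta N\ln(e^2s)}s\right)\le\frac{\delta N}{4\Delta}. \]
A pruned set $\cS$ is not poor, so it sends at least $2|\cS|/3$ edges to dead members. Pruning it therefore lowers the number of edges between live and dead members by at least $|\cS|/3$. All other deaths together contribute at most $E$ to this number, so at most $3E$ members are ever pruned. Hence at most $E+3\Delta E\le\delta N$ pieces ever have a dead neighbor.

The final paths contain every piece that is still usable. We have lost at most $2\delta n$ vertices to reserved runs. We have lost at most $\delta n$ to each of five other causes: leftovers, runs meeting $T$, passive pieces, bad pieces, and pieces with a dead neighbor.
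\end{proof}

The third ingredient is the connected core. Since the cuts in (A3) may have weight only $n/D$, we need to know that very few vertices are far from the large components. Let $L$ be the union of the components of $G_0$ with at least $D^2$ vertices.

\begin{lemma}\label{L:dominate}
There is a constant $\eta_0>0$ such that $\p(w(v,L)<\eta_0)\le3D^{-3}$ for every vertex $v$ and all large $n$.
\end{lemma}

\begin{proof}
Choose $\theta>0$ with $(1-e^{-\theta})(1-3\eps)c_->\theta$. We first show that
\begin{equation}\label{E:miss}
\p(U\cap L=\emptyset)\le e^{-\theta|U|}\qquad\text{whenever }|U|\le D.
\end{equation}
Start with $S=U$. Repeatedly query an unqueried pair with exactly one vertex in $S$, and add the other vertex to $S$ if the pair is an edge of $G_0$. Let $X$ be the number of successes so far, and let $W$ be the sum of the edge probabilities of the queried pairs. Then $\exp((1-e^{-\theta})W-\theta X)$ is a supermartingale. If $U\cap L=\emptyset$, the process ends with $|S|\le D^3$ and $X=|S|-|U|$. By (A2) we then have $W\ge((1-3\eps)c_--o(1))|S|$, so the supermartingale ends above $e^{\theta|U|}$. This proves \eqref{E:miss}.

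Let $j=\lceil12\theta^{-1}\ln D\rceil$. Take $\eta_0\le1/4$ so small that a $j$-set has at most $e^{\theta j/4}$ subsets of size at most $2\eta_0j$. By \eqref{E:miss}, a given $j$-set has at most $2\eta_0j$ vertices in $L$ with probability at most $e^{\theta j/4}e^{-\theta j/2}\le D^{-3}$. Now sample $j$ vertices independently, with probabilities proportional to $p_{vu}$. By (A1) they are distinct with probability $1-o(1)$. If $w(v,L)<\eta_0$, Markov's inequality shows that with conditional probability at least $1/2$, at most $2\eta_0j$ of them lie in $L$. Hence $\frac13\p(w(v,L)<\eta_0)\le D^{-3}$.
\end{proof}

The union bound over partitions of large connected sets in the next proof goes back to \cite{AKS82}. Here we first thin the giant component, so that the core occupies only a small fraction of the vertices.

\begin{theorem}\label{T:core}
For every $\tau>0$ there are a constant $\eta>0$ and random sets $M\subseteq T\subseteq V$, independent of $G_1$ and $G_3$, such that for each fixed $\beta>0$ the following hold a.a.s.
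\begin{enumerate}
\item\label{C:small} $|T|\le\tau n$, and all but $o(n/D)$ vertices $v$ satisfy $w(v,M)\ge\eta$.
\item\label{C:route} If $A,B\subseteq M$ have at least $\beta n$ vertices each and $|Z|\le n/(4D^5)$, then $G_0\cup G_2$ contains a path from $A$ to $B$ with at most $5D^5$ vertices, all in $T\setminus Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a large integer $r$ and then a small $\alpha>0$. Let $J$ and $J'$ be independent random subsets of $V$, each containing every vertex independently with probability $\alpha$. Put $M=L\cap J$ and $\eta=\alpha\eta_0/2$. By Lemma \ref{L:dominate}, Chernoff's bound and (A1), each $v$ has $w(v,M)<\eta$ with probability at most $4D^{-3}$. This gives the second half of (\ref{C:small}).

\emph{The skeleton.} Let $Y$ be a maximal subset of $L$ whose vertices are at pairwise $G_0$-distance more than $4r$. The balls $B(y,2r)$ with $y\in Y$ are disjoint. If one of them has fewer than $r^2$ vertices, then every vertex of $B(y,r)$ is $r$-slow, and there are at least $r$ such vertices. By Lemma \ref{L:bp}, a.a.s.\ $|Y|\le n/r^2+\xi_rn/r$.

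Every vertex of $L$ is within distance $4r$ of $Y$. So in each component of $G_0[L]$, the vertices of $Y\cup M$ can be connected to one another by paths of length at most $8r+1$. We obtain a forest in $G_0$ that contains $M$, has at most $n/D^2$ trees, and a.a.s.\ has at most
\[ 9r(|Y|+|J|)\le(9/r+9\xi_r+18r\alpha)n \]
vertices. Let $T$ be the union of its vertex set and $J'$. For large $r$ and small $\alpha$, a.a.s.\ $|T|\le\tau n$.

Delete from the forest all edges at vertices of $G_0$-degree more than $D$. A.a.s.\ there are at most $n/D^2$ such edges. Root each remaining tree, and repeatedly cut off a minimal rooted subtree with at least $D^2$ vertices. This partitions the forest into at most $3n/D^2$ trees with at most $2D^3$ vertices each, which we call \emph{blocks}.

\emph{Links.} A \emph{link} is a path $uxyv$ in $G_2$ with $u,v\in M$ and $x,y\in J'$. We claim that a.a.s.\ the following holds. Whenever the blocks are split into two classes, each containing at least $\beta n/2$ vertices of $M$, and $|Z'|\le n/D^2$, some link joins the two classes and avoids $Z'$.

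Condition on $G_0$ and $J$, and fix the two classes and $Z'$. Let $M_1,M_2$ be the corresponding parts of $M$. Set $\theta=\min\{\eta/2,\beta/4\}$ and $V_i=\{v:w(v,M_i)\ge\theta\}$. Then $V_1\cup V_2$ misses only $o(n/D)$ vertices. Since $w(V,M_i)\ge\beta n/2$, we have $|V_i|\ge\beta'n$, where $\beta'=\beta/(4c_+)$. We can therefore choose a set $S$ with $V_1\setminus V_2\subseteq S\subseteq V_1$ and $\beta'n/2\le|S|\le(1-\beta'/2)n$. By (A3),
\[ w(S,V_2\setminus S)\ge n/D-o(n/D). \]
So the number $X$ of links from $M_1$ to $M_2$ that avoid $Z'$ satisfies
\[ \e X\ge\alpha^2\eps^3\left((1-o(1))\theta^2\frac nD-4c_+^3|Z'|\right)=\Omega(n/D). \]
Expected degrees are bounded. Hence, given that a particular link is present, the expected number of links sharing a vertex with it is $O(1)$. Janson's inequality gives $\p(X=0)\le e^{-\Omega(n/D)}$. There are only $\exp(O(n\ln D/D^2))$ choices of the classes and of $Z'$, so the claim follows.

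\emph{Short paths.} Given $A,B,Z$, let $Z_1$ be the union of $Z$ and the blocks that meet $Z$. Then $|Z_1|\le n/(2D^2)$. Let $\cS_0$ be the set of blocks that meet $A$ and avoid $Z_1$. Obtain $\cS_{i+1}$ from $\cS_i$ by adding every block joined to $\cS_i$ by a link that avoids $Z_1$. All these blocks avoid $Z_1$.

If no block of $\cS_i$ meets $B$, the blocks of $\cS_{i+1}\setminus\cS_i$ contain at least $n/(2D^2)$ vertices. Otherwise we could add those vertices to $Z_1$ and contradict the claim for $\cS_i$ and its complement. Thus a block of $\cS_i$ meets $B$ for some $i\le2D^2$. We get a walk from $A$ to $B$ in $T\setminus Z$ with at most $(2D^2+1)(2D^3+2)\le5D^5$ vertices, and it contains the required path.
\end{proof}

\section{Long Cycles}

We now combine the three ingredients. The order in which the long paths are joined comes from the depth-first search argument of Ben-Eliezer, Krivelevich and Sudakov \cite{BKS}.

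\begin{theorem}\label{T:cycle}
Let $\cP$ be admissible, let $G=G(\cP)$, and let $\delta\in(0,1/4)$. For every sufficiently large fixed $\ell$, with probability at least $1-\delta-o(1)$,
\[ \cir(G)\ge\nu_\ell(G)-16\delta n. \]
\end{theorem}

\begin{proof}
Let $\ell$ be large enough that $4\ell^{-1/3}\le\delta$ and that Theorem \ref{T:ends} applies with degree bounds $(1+c_-)/2$ and $c_+$. Choose $\eps>0$ with $(1-3\eps)c_-\ge(1+c_-)/2$ and $2(2\ell+1)c_+\eps\le\delta$, and couple $G_0,\dots,G_3$ inside $G$. Take $\ell_1$ and $\tau$ from Theorem \ref{T:lengthen}, and let $\ell'=\max\{\ell,\ell_1\}$. A.a.s.\ at most $2\eps c_+n$ edges of $G$ lie outside $G_0$. Together with Theorem \ref{T:ends}, this gives
\begin{equation}\label{E:penalty}
\nu_{\ell'}(G_0)\ge\nu_\ell(G_0)-\delta n\ge\nu_\ell(G)-2\delta n.
\end{equation}

Take $M$, $T$ and $\eta$ from Theorem \ref{T:core}. Apply Theorem \ref{T:lengthen} with this $T$ and with penalty $\ell'$. Cut the resulting paths into $m$ oriented \emph{strands} of exactly $D^{11}$ vertices each, discarding what is left over. Then
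\[ mD^{11}\ge\nu_{\ell'}(G_0)-7\delta n-2n/D. \]
Call the first $\lceil\delta D^{11}\rceil$ vertices of a strand its \emph{entrance}, and the last $\lceil\delta D^{11}\rceil$ its \emph{exit}. Put $m_0=\lceil\delta n/D^{11}\rceil$. We may assume $m\ge4m_0$, since otherwise \eqref{E:penalty} shows that $\nu_\ell(G)-16\delta n$ is negative.

Now expose $G_3$. Let $X$ be the union of the entrances, or of the exits, of $m_0$ strands. Then $X\cap M=\emptyset$ and $w(X,M)\ge\eta(\delta^2-o(1))n$. Each $u\in M$ independently has a $G_3$-neighbor in $X$ with probability at least $\eps e^{-c_+}w(u,X)$. Set $\beta=\eps e^{-c_+}\eta\delta^2/3$. With probability $1-e^{-\Omega(n)}$, the set $X$ has at least $\beta n$ neighbors in $M$. There are $2^{o(n)}$ choices of $X$, so a.a.s.\ this holds for all of them.

A \emph{connector} from one strand to another is a path in $G$ from the exit of the first to the entrance of the second, whose interior is nonempty, lies in $T$, and has at most $5D^5$ vertices. Theorem \ref{T:core} now gives the following property.
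\begin{itemize}
\item[($*$)] For any two disjoint families of $m_0$ strands and any set $Z$ with $|Z|\le n/(4D^5)$, there is a connector from the first family to the second whose interior avoids $Z$.
\end{itemize}

Run a depth-first search on the strands. Each strand is unvisited, on the stack, or finished. Let $Z$ be the set of interior vertices of all connectors chosen so far. If the stack is empty, push an unvisited strand. Otherwise look for a connector from the top strand to an unvisited strand, with interior avoiding $Z$. If there is one, choose it and push that strand. If there is none, pop the top strand and call it finished. At all times $|Z|\le5D^5m\le n/(4D^5)$.

Stop when the numbers of finished and unvisited strands are equal. Since $Z$ only grows, no connector with interior avoiding $Z$ leads from a finished strand to an unvisited one. By ($*$), the stack holds more than $m-2m_0$ strands, and consecutive ones are joined by connectors with disjoint interiors. Apply ($*$) once more, from the top $m_0$ strands of the stack to the bottom $m_0$. This closes a cycle that passes from entrance to exit through at least $m-4m_0$ strands. Its length is at least
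\[ (m-4m_0)\bigl(D^{11}-2\lceil\delta D^{11}\rceil\bigr)\ge mD^{11}-(6\delta+o(1))n\ge\nu_{\ell'}(G_0)-14\delta n. \]
The theorem follows from \eqref{E:penalty}.
\end{proof}

Since $\delta$ is arbitrary, Theorem \ref{T:cycle} and \eqref{E:sandwich} prove item (\ref{M:nu}) of Theorem \ref{T:main}.

\section{The Limiting Constant}

To identify the constant we show that $\nu_\ell$ is a local parameter. We adapt the method of short augmentations, by which Nguyen and Onak \cite{NO} and Elek and Lippner \cite{EL} proved the same for the matching number.

\begin{lemma}\label{L:localopt}
For all integers $\ell\ge1$ and $\Delta\ge2$ and every $\delta>0$, there are $r$ and a bounded function $g$ of a rooted graph such that every $n$-vertex graph $H$ of maximum degree at most $\Delta$ satisfies
\[ \Bigl|\nu_\ell(H)-\sum_xg(B(x,r))\Bigr|\le\delta n. \]
\end{lemma}

\begin{proof}
Write $\Phi_\ell(F)=\sum_x\phi(\deg_Fx)$, where $\phi(0)=0$, $\phi(1)=\frac12-\ell$ and $\phi(2)=1$. Fix a large even integer $j$. A \emph{move} for $F$ is a connected set $Y$ of at most $j$ edges such that $F\triangle Y$ is a $2$-matching with positive gain $\Phi_\ell(F\triangle Y)-\Phi_\ell(F)$. Let $U(F)$ be the set of vertices that meet a move. We claim that
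\begin{equation}\label{E:moves}
\nu_\ell(H)-\Phi_\ell(F)\le80(\ell+1)n/j+4(2\ell+1)j\,|U(F)|.
\end{equation}

Let $F^*$ be $\ell$-optimal. At each vertex, pair edges of $F\setminus F^*$ with edges of $F^*\setminus F$ as far as possible. If two edges remain, pair them with each other. The pairings split $F\triangle F^*$ into open and closed trails. At each vertex at most one trail changes the degree. So each trail can be applied to $F$ separately, and their gains add up to $\nu_\ell(H)-\Phi_\ell(F)$.

Cut every trail with more than $j$ edges into segments of between $j/2$ and $j$ edges. From each segment remove its first and last edges, unless they belong to $F$. An edge outside $F$ that remains in a segment keeps any partners it has in $F$. Hence applying a segment to $F$ still gives a $2$-matching. There are at most $4n/j$ segments, so the cutting affects the sum of the gains at no more than $16n/j$ vertices. At each of these it changes the sum by at most $5(\ell+1)$. The trails and segments of positive gain are edge-disjoint moves. There are at most $4|U(F)|$ of them, and each gains at most $(2\ell+1)j$. This proves \eqref{E:moves}.

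Starting from $F_0=\emptyset$, obtain $F_{i+1}$ from $F_i$ as follows. Give the vertices fresh independent uniform labels. Each vertex of $U(F_i)$ whose label is the smallest within distance $2j$ applies a uniformly random move that meets it. These moves are vertex-disjoint and each gains at least $1$, so
\[ \e\Phi_\ell(F_{i+1})-\e\Phi_\ell(F_i)\ge\Delta^{-2j-1}\e|U(F_i)|. \]
As $0\le\Phi_\ell(F_i)\le n$, for every $s$ there is $i<s$ with $\e|U(F_i)|\le\Delta^{2j+1}n/s$. Choose $j$ and then $s$ large. By \eqref{E:moves},
\[ \nu_\ell(H)\ge\e\Phi_\ell(F_s)\ge\e\Phi_\ell(F_i)\ge\nu_\ell(H)-\delta n. \]
Finally, $\e\,\phi(\deg_{F_s}x)$ depends only on a ball of bounded radius about $x$. Take this to be $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}, items (\ref{M:f})--(\ref{M:exp})]
Suppose that (A1) holds and all expected degrees are $c+o(1)$. The right side of \eqref{E:local} then converges to an expectation for the Poisson$(c)$ branching process. Delete all edges at vertices of degree more than $\Delta$. This is a local operation, and by \eqref{E:deg} it changes $\nu_\ell$ by at most $4(2\ell+1)c_+^2n/\Delta$. Apply Lemma \ref{L:localopt} and \eqref{E:local} to the remaining graph, and let $\Delta\to\infty$ and $\delta\to0$. We find that $\nu_\ell(G)/n$ converges in probability to a constant $f_\ell(c)$ that depends only on $\ell$ and $c$.

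Define
\[ f(c)=\inf_\ell f_\ell(c)=\lim_{\ell\to\infty}f_\ell(c). \]
The upper bound in item (\ref{M:f}) follows from \eqref{E:sandwich}, and the lower bound from Theorem \ref{T:cycle}.

Coupling $\mathcal G(n,c/n)$ for different values of $c$ shows that each $f_\ell$ is nondecreasing and Lipschitz. By Theorem \ref{T:ends}, on any compact subset of $(1,\infty)$ we have $0\le f_\ell-f\le4\ell^{-1/3}$ for all large $\ell$. Hence $f$ is nondecreasing and continuous. The long paths of \cite{AKS81} show that $f(c)>0$ for $c>1$, and that $f(c)\to1$ as $c\to\infty$.

It remains to check admissibility. For item (\ref{M:exp}) take $D=\lfloor d^{1/13}\rfloor$. Then $w(S,S)\le c|S|^2/d$ gives (A2), and the eigenvalue bound $w(S,V\setminus S)\ge c\zeta|S||V\setminus S|/n$ gives (A3). The same argument on the complete graph proves item (\ref{M:er}).

For item (\ref{M:cube}) take $D=d^2$. The edge-isoperimetric inequality for the hypercube \cite{Harper} says that a set $S$ spans at most $\frac12|S|\log_2|S|$ edges. So $w(S,S)\le c|S|\log_2|S|/d$, which gives (A2). The same inequality gives $w(S,V\setminus S)\ge c|S|/d$ for $|S|\le n/2$, and hence (A3). Condition (A1) is immediate.
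\end{proof}

\section{Stochastic Kronecker Graphs}

As in \cite{RY}, the \emph{signature} $\sigma(u)$ of a word $u\in[k]^t$ is the vector of its letter frequencies. For $\eta>0$, let $V_\eta$ be the set of words whose signature is within Euclidean distance $\eta$ of the uniform vector. By Hoeffding's inequality, $|V\setminus V_\eta|\le ne^{-\Omega(t)}$.

\begin{lemma}\label{L:tensor}
Let $k\ge2$, and let $X$ be a symmetric doubly stochastic $k\times k$ matrix whose graph is connected and non-bipartite. Fix $c>1$ and $\eta>0$. The restriction of $cX^{\otimes t}$ to $V_\eta$, with its diagonal removed, is admissible and has expected degrees $c+o(1)$.
\end{lemma}

\begin{proof}
Every entry of $X$ is less than $1$, and all eigenvalues except the top one have absolute value at most some $\lambda<1$. Take $D=t$. The entries of $X^{\otimes t}$ are exponentially small in $t$, which gives (A2) and the second half of (A1).

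For the degrees we use the Markov chain correspondence of \cite{RY}. A step of $X^{\otimes t}$ from $u$ updates the letters independently, and the expected new signature is $\sigma(u)X$. For $u\in V_\eta$ this vector is within $\lambda\eta$ of the uniform vector. By Hoeffding's inequality the step stays in $V_\eta$ with probability $1-e^{-\Omega(t)}$. Thus all expected degrees are $c+o(1)$.

Finally, $X^{\otimes t}$ has spectral gap at least $1-\lambda$. A set $S\subseteq V_\eta$ therefore sends weight at least $c(1-\lambda)|S||V\setminus S|/n$ to $V\setminus S$, of which only $o(n)$ goes to $V\setminus V_\eta$. This gives (A3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:kron}]
For item (\ref{K:crit}), apply Lemma \ref{L:tensor} with $X=P$ and with $\eta=2$, so that $V_\eta=V$. Then use Theorem \ref{T:main}.

Now let $P$ be positive and put $X=RPR$. Then
\[ P^{\otimes t}_{uv}=X^{\otimes t}_{uv}\prod_{i=1}^tr_{u_i}^{-1}r_{v_i}^{-1}. \]
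So there is a constant $C=C(P)$ such that, for $u,v\in V_\eta$,
\[ \bigl(\kappa(P)e^{-C\eta}\bigr)^tX^{\otimes t}_{uv}\le P^{\otimes t}_{uv}\le\bigl(\kappa(P)e^{C\eta}\bigr)^tX^{\otimes t}_{uv}. \]

If $\kappa(P)<1$ and $\eta$ is small, the expected number of edges inside $V_\eta$ is at most $ne^{-\Omega(t)}$. A cycle has at most $2|V\setminus V_\eta|$ other edges. Markov's inequality gives item (\ref{K:sub}).

If $\kappa(P)>1$ and $\eta$ is small, then for each fixed $c$ and large $t$ we have $P^{\otimes t}\ge cX^{\otimes t}$ on $V_\eta$. By Lemma \ref{L:tensor} and Theorem \ref{T:main}, a.a.s.\ there is a cycle of length $(f(c)-o(1))n$. Letting $c\to\infty$ gives item (\ref{K:sup}).
\end{proof}

To compare $\kappa(P)$ with the threshold in \cite{RY}, apply the weighted inequality of arithmetic and geometric means:
\[ c_i=\sum_j\frac{X_{ij}}{r_ir_j}\ge\frac1{r_i}\prod_jr_j^{-X_{ij}}. \]
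Multiplying over $i$ gives $\prod_ic_i\ge\kappa(P)^k$. Equality holds exactly when the $r_j$ are all equal, that is, when the column sums are all equal.

\section{Concluding Remarks}

Neither expansion hypothesis can simply be dropped from Theorem \ref{T:main}. The disjoint union of two copies of $\mathcal G(n,c/n)$ satisfies everything but (A3). For (A2), split the vertices into groups of $d\approx\ln n$ vertices. Use edge probability $c/d$ within groups and $1/(d^2n)$ between them. Then (A1) and (A3) hold with $D=d^3$, and $\nu(G)$ is linear in $n$, but all components have polylogarithmic size. We have made no attempt to optimize the exponent $12$.

The proof describes $f$ as a limit of local quantities, but does not give a formula for it. It would be interesting to know whether the cavity prediction of \cite{MS} equals $f(c)$ for all $c>1$. We have also not determined the longest cycle of a stochastic Kronecker graph when $\kappa(P)=1$ and the column sums differ, or the threshold for general generating matrices with zero entries.

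\end{document}
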